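\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{mthm}[dfn]{Main Theorem}
\newtheorem{add}[dfn]{Addendum}
\newtheorem{app}[dfn]{Application}
\newtheorem{ex}[dfn]{Example}
\newtheorem{ass}[dfn]{Assumption}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{sublem}[dfn]{Sublemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cons}[dfn]{Consequence}

\def\proof{\par\medskip\noindent{\it Proof: }}
\def\qed{\hfill$\square$\par\medskip}
\def\R{\mathbb R}
\def\geo{\partial_{\infty}}
\def\tits{\partial_{Tits}}
\def\eps{\epsilon}
\def\Si{\Sigma}
\def\cH{{\cal H}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}
\title{A characterization of symmetric spaces and Euclidean buildings
of higher rank by the apartment axiom at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
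Let $X$ be a locally compact, geodesically complete Hadamard space whose Tits boundary has dimension $n-1\geq1$. We show that if any two antipodes at infinity lie in a unit $(n-1)$-sphere, then $X$ is a symmetric space, a Euclidean building or a metric product. This strengthens Leeb's theorem, in which the boundary is assumed to be a spherical building. The same conclusion holds if every geodesic lies in an $n$-flat and no space of strong asymptote classes contains an $n$-flat. As an application we prove higher rank rigidity for cocompact Hadamard spaces in which every geodesic lies in a flat of maximal dimension. This was known, by work of Stadler, in the presence of a periodic flat.

\tableofcontents

\section{Introduction}

\subsection{Background, main result and an application}

A {\em Hadamard space} is a complete CAT(0) space. We refer to complete geodesics as {\em lines}, and call the space {\em geodesically complete} if every segment lies in a line. The ideal boundary $\geo X$ of a Hadamard space $X$ carries the cone topology and the Tits angle metric $\angle$. With the latter it is a CAT(1) space $\tits X$, whose dimension we understand in the sense of Kleiner \cite{Kl}. Points at distance $\pi$ are {\em antipodes}. A locally compact Hadamard space with discrete Tits boundary is a {\em visibility space}.

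For a symmetric space of noncompact type or a Euclidean building of rank $n$, the Tits boundary is a spherical building of dimension $n-1$. Leeb proved a converse:

\begin{thm}[{\cite[Main Theorem]{Le}}]
\label{leeb}
A locally compact, geodesically complete Hadamard space whose Tits boundary is a connected, thick and irreducible spherical building is a Riemannian symmetric space or a Euclidean building.
\end{thm}

The building hypothesis consists of two parts. One is the {\em apartment axiom}: any two points lie in a unit sphere of top dimension. The other is a finiteness condition: these spheres branch only along the walls of a finite reflection group.

In the known criteria the finiteness comes from an additional assumption. Lytchak \cite{Ly} starts from a proper closed subset which is invariant under taking antipodes. Building on this, Balser and Lytchak \cite[Theorem 1.6]{BL} showed that a finite-dimensional CAT(1) space satisfying the apartment axiom for antipodes is a building, provided it has a non-empty open relatively compact subset. Tits boundaries are typically not locally compact, and finding such a subset is the main difficulty in applications. Stadler \cite{St1} finds one if $X$ contains a {\em periodic} flat of top dimension, that is, one on which a group of isometries of $X$ acts properly and cocompactly.

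Our main result says that no additional assumption is needed.

\begin{mthm}
\label{main}
Let $X$ be a locally compact, geodesically complete Hadamard space with $\dim\tits X=n-1\geq1$. Suppose that any two antipodes in $\tits X$ lie in a unit $(n-1)$-sphere.

Then $\tits X$ is a spherical building, and $X$ is a finite metric product of Euclidean spaces, visibility spaces, and irreducible symmetric spaces and Euclidean buildings of rank $\geq2$. In particular, if $X$ does not split, it is a symmetric space or a Euclidean building.
\end{mthm}

The products in the conclusion satisfy the hypothesis, so \ref{main} characterizes them. It contains \ref{leeb}, which we use in the last step of the proof and do not reprove.

As a condition on a CAT(1) space, the apartment axiom is strictly weaker than being a building, and the local compactness of $X$ is what closes the gap:

\begin{ex}
\rm For every $m\geq2$ there is a thick 1-dimensional spherical building with edges of length $\pi/m$ \cite{Ti}. Let $B$ be an ultralimit of these for $m\to\infty$. Small balls in $B$ are trees, and any two points of $B$ lie on a unit circle. Every point is a branch point, so $B$ is neither a building nor a join. The Euclidean cone over $B$ satisfies all hypotheses of \ref{main} except for local compactness.
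\end{ex}

Our argument also applies if only the endpoints of lines are known to lie in top-dimensional spheres. We then need a condition on the spaces $X_\xi$ of strong asymptote classes of rays, which are recalled in section \ref{secstrong}.

\begin{add}
\label{addendum}
Let $X$ be a locally compact, geodesically complete Hadamard space with $\dim\tits X=n-1\geq1$. Suppose that every line lies in an $n$-flat, and that none of the spaces $X_\xi$, $\xi\in\geo X$, contains an $n$-flat. Then the conclusion of \ref{main} holds.
\end{add}

We do not know whether the condition on the spaces $X_\xi$ can be omitted. It is automatic for cocompact spaces, and this gives our application.

Ballmann's Higher Rank Rigidity Conjecture, in the form stated in \cite{St2}, concerns locally compact Hadamard spaces with a properly discontinuous cocompact group action in which every geodesic lies in a flat of dimension $\geq2$. It predicts that they are symmetric spaces, Euclidean buildings or products. For manifolds this is the theorem of Ballmann \cite{Ba} and Burns--Spatzier \cite{BS}. We obtain the case where the flats have maximal dimension, and the group need not be discrete.

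\begin{app}
\label{application}
Let $X$ be a locally compact, geodesically complete Hadamard space with cocompact isometry group, and let $n\geq2$ be the largest dimension of a flat in $X$. If every line lies in an $n$-flat, then $X$ is a Riemannian symmetric space or a Euclidean building, or it splits as a non-trivial metric product.
\end{app}

Stadler proved this assuming that $X$ contains a periodic $n$-flat \cite[Corollary B]{St1}. The existence of such a flat in this situation is recorded as an open problem in \cite{St0}. For discrete groups he also treated spaces containing a periodic $n$-flat which bounds no flat half-space \cite{St2}, and he settled the case without 3-flats \cite{St3}; see also Ricks \cite{Ri}. Those results allow situations not covered by \ref{application}, and we do not prove the conjecture in general.

\subsection{The idea of the proof}

Take $n=2$ and fix a 2-flat $F\subset X$. We have to find an arc in $\geo F$ along which $\tits X$ does not branch.

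For $y\in X$ the Busemann functions $b_\xi(y)$, $\xi\in\geo F$, are the values of a convex function on $F$. At almost every $\xi$ all these functions are differentiable, and their gradients define a 1-Lipschitz retraction $\beta_\xi:X\to F$. We show that {\em every point of $X$ lies in a flat which $\beta_\xi$ maps isometrically}. This property passes to limits. As a result, flat half-planes can be transported between asymptotic lines even before the boundary is known to be a building (section \ref{sectransport}).

A half-plane branching off $F$ determines a line in $F$, its {\em mirror}. We transport other half-planes around the three flats which it forms with the two halves of $F$. This is the holonomy argument of \cite[section 3]{Le}, except that we keep track of positions in $F$. It shows that the mirrors are permuted by the reflections in the mirrors. These reflections need not extend to $X$, but they can take over the role of the periodic flat in \cite{St1}. If there were infinitely many directions of mirrors, the reflections would bring infinitely many half-planes into a bounded region. As in \cite{St1}, this contradicts local compactness (section \ref{secwalls}).

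It remains to exclude branching at infinity which is not caused by half-planes. For this we combine a degree argument with John's theorem on local bilipschitz maps \cite{Jo}. Higher rank is handled by induction over cross sections of parallel sets (section \ref{secregular}).

\section{Preliminaries}

\subsection{Hadamard spaces}

General references are \cite{BH} and \cite[section 2]{KL}. A flat $F$ is {\em asymptotic} to $\xi$ if $\xi\in\geo F$, and then $-\xi$ denotes the antipode of $\xi$ in $\geo F$. The parallel set of a $k$-flat $f$ splits as $P(f)\cong f\times CS(f)$. Its Tits boundary is the join of $\tits f$ and $\tits CS(f)$, so that
\begin{equation}
\label{dimcs}
\dim\tits CS(f)\leq\dim\tits X-k .
\end{equation}
Flats with the same ideal boundary are parallel. A locally compact Hadamard space with empty ideal boundary is compact. We will use the following facts.

\begin{itemize}
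\item[(H1)] If $X$ is locally compact and $\dim\tits X\leq n-1$, then every unit $(n-1)$-sphere in $\tits X$ bounds an $n$-flat \cite[Proposition 2.1]{Le}.

\item[(H2)] A Tits geodesic of length $\pi$ joining the endpoints of a line $c$ is the ideal boundary of a flat half-plane bounded by $c$; see \cite[section 2]{CM}.

\item[(H3)] Let $S$ be a unit $d$-sphere in a CAT(1) space of dimension $d$. Every point $z$ has an antipode in $S$, and a segment of length $<\pi$ from $z$ to a point of $S$ extends within $S$ to an antipode of $z$ \cite[Lemma 2.1]{BL}. Consequently a point $z\notin S$ has at least two antipodes in $S$: if $z'$ is one, then either $-z'$ is another one, or we extend the segment from $z$ to $-z'$.

\item[(H4)] In a CAT(1) space, the union of the geodesics joining two points at distance $\pi$ is a spherical suspension \cite[Lemma 4.1]{Ly}.

\item[(H5)] The derivative of a Busemann function $b_\xi$ at $x$ in the direction $u$ is $-\cos\angle_x(u,\xi)$. Its asymptotic slope along a ray to $\zeta$ is $-\cos\angle(\xi,\zeta)$. In particular, a ray along which $b_\xi$ decreases with unit speed is asymptotic to $\xi$, and
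\begin{equation}
\label{lip}
b_\xi-b_\eta\ \hbox{ is Lipschitz with constant }\ 2\sin\tfrac12\angle(\xi,\eta).
\end{equation}
\end{itemize}

The Tits angle is lower semicontinuous in the cone topology. If $X$ is locally compact, then $\geo X$ is compact and metrizable, normalized Busemann functions depend continuously on their centers, and any sequence of $n$-flats meeting a bounded set subconverges.

\subsection{Spaces of strong asymptote classes}
\label{secstrong}

For two rays asymptotic to $\xi$, the infimum of the distances between their points defines a pseudometric. The associated complete metric space $X_\xi$ is a Hadamard space \cite[section 2.1.3]{Le}. Sending $x$ to the ray from $x$ to $\xi$ defines a map $p_\xi:X\to X_\xi$ with dense image.

In an ultralimit of $X$ with base points going out along one of them, two asymptotic rays become parallel lines and bound a flat strip. Hence the rays $\rho_i$ from $x_i$ to $\xi$ satisfy
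\begin{equation}
\label{strip}
\lim_{t\to\infty}d(\rho_1(t),\rho_2(t))^2=(b_\xi(x_1)-b_\xi(x_2))^2+d(p_\xi x_1,p_\xi x_2)^2 .
\end{equation}
The distance on the left is non-increasing, so $(b_\xi,p_\xi):X\to\R\times X_\xi$ is 1-Lipschitz.

If $c$ is a line with $c(\infty)=\xi$, this map is isometric on $P(c)$, and {\em we regard $CS(c)$ as a closed convex subset of $X_\xi$}. In particular an $n$-flat $F$ asymptotic to $\xi$ has as image an $(n-1)$-flat
\[ F_\xi:=p_\xi(F)\subseteq X_\xi,\qquad \geo F_\xi=\Si_\xi\geo F .\]

\subsection{Support functions}

Let $F\subseteq X$ be an $n$-flat. We choose an origin $o\in F$, regard $F$ as a Euclidean vector space with unit sphere $\geo F$, and normalize Busemann functions to vanish at $o$. The {\em support function} of $y\in X$ is
\[ h_y:F\to\R,\qquad h_y(v)=|v|\,b_{v/|v|}(y),\quad h_y(0)=0. \]
It is the limit for $R\to\infty$ of the functions $v\mapsto(d(y,Rv)^2-|Rv|^2)/2R$. These are convex by the CAT(0) inequality, so $h_y$ is convex. For $y\in F$ we have $h_y=-\<y,\cdot\>$.

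Let $\xi\in\geo F$. A unit vector $e\perp\xi$ is a point of $\geo F_\xi$. We denote by $B_e$ its Busemann function on $X_\xi$, normalized at $p_\xi o$, and by $D_e$ the one-sided derivative in the direction $e$.

\begin{lem}
\label{derivative}
$D_eh_y(\xi)=B_e(p_\xi y)$. In particular this is a 1-Lipschitz function of $y$.
\end{lem}
\proof
Put $\eta_t=\cos t\,\xi+\sin t\,e$ and
\[ \varphi(y):=D_eh_y(\xi)=\lim_{t\searrow0}\frac{b_{\eta_t}(y)-b_\xi(y)}{t}. \]
The map $(b_\xi,p_\xi)$ is 1-Lipschitz and isometric on $F$. Hence $b_{\eta_t}\geq\cos t\,b_\xi+\sin t\,B_e\circ p_\xi$ for $0\leq t\leq\pi$, and so $\varphi\geq B_e\circ p_\xi$.

By (\ref{lip}), $\varphi$ is 1-Lipschitz. Along a ray to $\xi$ the slope of $b_{\eta_t}-b_\xi$ lies in $[0,1-\cos t]$, so $\varphi$ is constant along such rays. Thus $\varphi$ descends to a 1-Lipschitz function on $X_\xi$. Since $\varphi(se)=-s$, we get $\varphi(y)\leq d(p_\xi y,p_\xi(se))-s$, and the right hand side tends to $B_e(p_\xi y)$ as $s\to\infty$.
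\qed

\begin{dfn}
\rm A point $\xi\in\geo F$ is {\bf smooth} for $F$ if all functions $h_y$, $y\in X$, are differentiable at $\xi$. In this case we define $\beta_\xi=\beta^F_\xi:X\to F$ by $\beta_\xi(y)=-\nabla h_y(\xi)$.
\end{dfn}

\begin{lem}
\label{smooth}
1.\ If $X$ is locally compact, the smooth points are dense in $\geo F$.

2.\ $\xi$ is smooth if and only if $X_\xi=P(F_\xi)$, that is, $X_\xi\cong F_\xi\times Z$.

3.\ If $\xi$ is smooth, $\beta_\xi$ is a 1-Lipschitz retraction. It is isometric on an $n$-flat $G$ if and only if $G$ is asymptotic to $\xi$ and $G_\xi$ is parallel to $F_\xi$.
\end{lem}
\proof
The convex homogeneous function $h_y$ is differentiable at $\xi$ if and only if $D_eh_y(\xi)+D_{-e}h_y(\xi)=0$ for all $e\perp\xi$. For fixed $y$ this holds at almost every $\xi$, and by \ref{derivative} it suffices to check it for a countable dense set of points $y$. This proves 1.

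Smoothness thus means that $B_e+B_{-e}\equiv0$ for all $e$. For a single $e$ this says that each point of $X_\xi$ lies on a line from $-e$ to $e$. Applying this to an orthonormal basis gives 2.

In the smooth case $\beta_\xi$ is the composition of $(b_\xi,p_\xi)$ with the projection $\R\times X_\xi\to\R\times F_\xi\cong F$. Together with (H5) this gives 3.
\qed

The next lemma says that the Tits boundary cannot branch at a smooth point if there are enough lines.

\begin{lem}
\label{nobranch}
Let $\dim\tits X=n-1\geq1$, let $\xi$ be smooth for the $n$-flat $F$, and let $\zeta\in\tits X$ with $0<\delta:=\angle(\zeta,\xi)<\pi$. Suppose that every antipode of $\zeta$ which lies in $\geo F$ at distance $\pi-\delta$ from $\xi$ is joined to $\zeta$ by a line. Then the direction from $\xi$ to $\zeta$ belongs to $\Si_\xi\geo F$.
\end{lem}
\proof
Otherwise this direction has two distinct antipodes $e_1,e_2\in\Si_\xi\geo F$, by (H3). Continue the segment from $\zeta$ to $\xi$ within $\geo F$ in the direction $e_i$ to a geodesic of length $\pi$. By assumption and (H2), this geodesic bounds a flat half-plane. Let $\rho_i$ be a ray to $\zeta$ in the boundary line of that half-plane. For small $t\geq0$,
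\[ (h_{\rho_i(R)}-h_{\rho_i(0)})(\cos t\,\xi+\sin t\,e_i)=-R\cos(\delta+t). \]
So the vector $\beta_\xi\rho_i(R)-\beta_\xi\rho_i(0)$ has the components $R\cos\delta$ along $\xi$ and $-R\sin\delta$ along $e_i$. Its length is at most $R$, hence it equals $R(\cos\delta\,\xi-\sin\delta\,e_i)$. But the rays $\rho_1,\rho_2$ are asymptotic and $\beta_\xi$ is Lipschitz, so $e_1=e_2$, a contradiction.
\qed

\subsection{Groups generated by reflections}

The {\em direction} of an affine hyperplane is its parallelism class. The mirrors of a discrete group generated by reflections in Euclidean space have only finitely many directions \cite[Chapter V, \S3.6]{Bo}. We need a version for groups which may be non-discrete.

\begin{lem}
\label{euclid}
Let $\cH$ be a set of hyperplanes in a Euclidean space $E$, and let $W$ be the group generated by the reflections in them. Suppose that $\cH$ is a union of $W$-invariant subsets $\cH_\rho$ such that, for each $\rho$, the members of $\cH_\rho$ meeting any given ball have only finitely many directions. Then $\cH$ has only finitely many directions.
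\end{lem}
\proof
Let $\bar W$ be the closure of $W$ in $Isom(E)$, and let $V$ be its identity component. Since $\bar W$ is a Lie group, $V$ is open in $\bar W$ and $W\cap V$ is dense in $V$.

Let $H\in\cH$. For $g\in W$ near the identity the hyperplanes $gH$ meet a fixed ball, so they have finitely many directions. By continuity and connectedness, the linear parts of the elements of $V$ fix the normal vectors of $H$. They also fix all vectors orthogonal to all normals. So $V$ is a vector space of translations. It is normalized by $W$, hence the normal of each $H\in\cH$ lies in $V$ or in $V^\perp$.

Consider first the hyperplanes with normal in $V$. Each of them can be moved by $W\cap V$ so as to meet the unit ball. Hence each of their $W$-orbits has finitely many directions. Choose finitely many orbits whose normals span the same subspace as all normals in $V$. The linear reflections in question permute the unit normals of these orbits and fix the orthogonal complement of their span. So there are only finitely many such linear reflections.

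The reflections in the hyperplanes with normal in $V^\perp$ generate a group which acts trivially on the first factor of $E\cong V\times V^\perp$. This group meets the open subgroup $V$ trivially and is therefore discrete. So these hyperplanes have finitely many directions, too.
\qed

\section{Transport between asymptotic lines}
\label{sectransport}

\subsection{Admissible spaces}

We isolate a property which follows from the hypotheses of either \ref{main} or \ref{addendum}, and which is inherited by cross sections.

\begin{dfn}
\rm A locally compact Hadamard space $X$ is {\bf $n$-admissible} if $\dim\tits X\leq n-1$, $X$ contains an $n$-flat, and the following holds for every $n$-flat $F$ and every smooth point $\xi\in\geo F$: each point of $X$ lies in an $n$-flat on which $\beta^F_\xi$ is isometric.
\end{dfn}

\begin{prop}
\label{admissible}
A space satisfying the hypotheses of \ref{main} or of \ref{addendum} is $n$-admissible.
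\end{prop}
\proof
In both cases $X$ contains an $n$-flat; in the first case we use (H1). Let $\xi$ be smooth for the $n$-flat $F$, so that $X_\xi\cong F_\xi\times Z$, and let $y\in X$. Extend the ray from $y$ to $\xi$ to a line $c$. By \ref{smooth} we need an $n$-flat $G\ni y$ asymptotic to $\xi$ with $G_\xi$ parallel to $F_\xi$.

In the situation of \ref{addendum}, take any $n$-flat $G\supset c$. If $G_\xi$ were not a layer $F_\xi\times\{z\}$, some line in it would project onto a line in $Z$, and $X_\xi$ would contain an $n$-flat.

In the situation of \ref{main}, any two antipodes lie in the boundary of an $n$-flat by (H1), and so they are joined by a line. In particular there is an $n$-flat $F'\subseteq P(c)$ asymptotic to $\xi$. By \ref{nobranch} the sphere $\Si_\xi\geo F'$ is contained in $\Si_\xi\geo F$, hence equal to it.

For a direction $e$ in this sphere, let $\eta_t\in\geo F$ and $\eta'_t\in\geo F'$ be the geodesics with initial direction $e$. Then $\angle(\eta_t,\eta'_t)=o(t)$. By (\ref{lip}) and \ref{derivative}, the two Busemann functions on $X_\xi$ which $e$ defines by means of $F$ and of $F'$ differ by a constant. Thus $\geo F_\xi=\geo F'_\xi\subseteq\geo CS(c)$. It follows that the closed convex subset $CS(c)\subseteq F_\xi\times Z$ is a union of layers. The layer through $p_\xi y$ corresponds to the desired flat $G\subseteq P(c)$.
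\qed

\subsection{Limits of retractions}

\begin{ass}
\label{standing}
From here to the end of section \ref{secantipodes}, $X$ is $n$-admissible and $n\geq2$.
\end{ass}

\begin{prop}
\label{limit}
Let $F$ be an $n$-flat, $\xi\in\geo F$ and $e\in\geo F_\xi$. There is a 1-Lipschitz map $\beta:X\to F$ with the following properties.

1.\ For all $y\in X$, the vector $-\beta(y)$ is a subgradient of $h_y$ at $\xi$, and $\<-\beta(y),e\>=D_eh_y(\xi)$.

2.\ Every point of $X$, and every line asymptotic to $\xi$, lies in an $n$-flat $G$ on which $\beta$ is isometric. Such a flat is asymptotic to $\xi$, and $e\in\geo G_\xi$.
\end{prop}
\proof
Choose smooth points $\xi_k\to\xi$ in $\geo F$ with $(\xi_k-\xi)/|\xi_k-\xi|\to e$. After passing to a subsequence, the retractions $\beta_{\xi_k}$ converge locally uniformly to a map $\beta$. Being a limit of gradients, $-\beta(y)$ is a subgradient of $h_y$ at $\xi$. Any other subgradient $g$ satisfies $\<\nabla h_y(\xi_k)-g,\xi_k-\xi\>\geq0$, hence $\<-\beta(y),e\>\geq\<g,e\>$. The maximum of $\<g,e\>$ over all subgradients is $D_eh_y(\xi)$. This proves 1.

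Each point $y$ lies in $n$-flats $G_k$ on which $\beta_{\xi_k}$ is isometric. They subconverge to a flat $G\ni y$ on which $\beta$ is isometric. By part 1 and \ref{derivative} we have $\<-\beta,\xi\>=b_\xi$ and $\<-\beta,e\>=B_e\circ p_\xi$. So $b_\xi$ decreases with unit speed along a ray in $G$, and $B_e$ does so along a ray in $G_\xi$. Hence $\xi\in\geo G$ and $e\in\geo G_\xi$.

If $c$ is a line with $c(\infty)=\xi$, such a flat through $c(-k)$ contains $c([-k,\infty))$. A limit of these flats contains $c$.
\qed

\begin{cons}[Transport]
\label{transport}
Let the $n$-flat $F$ and the line $c$ both be asymptotic to $\xi$. Then $c$ lies in an $n$-flat, and $\geo F_\xi\subseteq\geo CS(c)$ as subsets of $\geo X_\xi$.
\end{cons}
\proof
The flats $G\supset c$ of \ref{limit} satisfy $G_\xi\subseteq CS(c)$, and $e\in\geo F_\xi$ was arbitrary.
\qed

\subsection{Regular points and cross sections}

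\begin{lem}
\label{criterion}
Let $c$ be a line in an $n$-flat $F$, and put $\xi=c(\infty)$. Then $\xi$ is smooth for $F$ if and only if $\geo P(c)=\geo F$. In this case the parallel set of every line asymptotic to $\xi$ is the product of an $n$-flat and a compact space, and $G_\xi$ is parallel to $F_\xi$ for every $n$-flat $G$ asymptotic to $\xi$.
\end{lem}
\proof
Suppose that $\xi$ is smooth, so $X_\xi\cong F_\xi\times Z$, and let $c'$ be a line asymptotic to $\xi$. By \ref{transport}, $CS(c')=F_\xi\times Z'$ with $Z'\subseteq Z$ closed and convex. By (\ref{dimcs}), $Z'$ has empty boundary and is therefore compact. This gives the last sentence and, for $c'=c$, the equality $\geo P(c)=\geo F$.

Conversely, suppose that $\geo P(c)=\geo F$. By \ref{limit}, any $y\in X$ lies in an $n$-flat $G$ asymptotic to $\xi$. By \ref{transport}, $\geo G_\xi\subseteq\geo CS(c)=\geo F_\xi$. These two $(n-2)$-spheres must coincide, so $G_\xi$ is parallel to $F_\xi$ and $p_\xi y\in P(F_\xi)$. Hence $\xi$ is smooth.
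\qed

We call $\xi\in\geo X$ {\bf regular} if it is smooth for some $n$-flat. The criterion in \ref{criterion} is symmetric in the two ends of $c$, and we obtain:

\begin{cons}
\label{regular}
A regular point $\xi$ is smooth for every $n$-flat $F$ asymptotic to it, and $\beta^F_\xi$ is isometric on every $n$-flat asymptotic to it. If one endpoint of a line is regular, then so is the other.
\end{cons}

\begin{lem}
\label{inherit}
If the line $c$ lies in an $n$-flat, then $Y=CS(c)$ is $(n-1)$-admissible.
\end{lem}
\proof
$Y$ is locally compact, it contains an $(n-1)$-flat, and $\dim\tits Y\leq n-2$. Let $f\subseteq Y$ be an $(n-1)$-flat, and let $\eta\in\geo f$ be smooth for $f$ in the space $Y$. Identify $Y$ with $\{0\}\times Y\subset\R\times Y=P(c)$. Apply \ref{limit} to $F=\R\times f$, $\xi=c(\infty)$ and $e=\eta$, with an origin in $f$.

For $y\in Y$, the support functions with respect to $F$ and $f$ are related by $h^F_y(s,v)=h^f_y(v)$. So part 1 of \ref{limit} says that $-\beta(y)$ lies in $f$, is a subgradient of $h^f_y$ at $0$, and satisfies $\<-\beta(y),\eta\>=h^f_y(\eta)$. It is therefore a subgradient of $h_y^f$ at $\eta$. Since $\eta$ is smooth, $\beta|_Y=\beta^f_\eta$.

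By part 2, the line $\R\times\{y\}$ lies in an $n$-flat on which $\beta$ is isometric. This flat has the form $\R\times g$ with an $(n-1)$-flat $g\subseteq Y$ through $y$, and $\beta^f_\eta$ is isometric on $g$.
\qed

\section{Walls}
\label{secwalls}

\begin{dfn}
\rm Let $F$ be an $n$-flat and $f\subset F$ a hyperplane. The sphere $\geo f$ is a {\bf wall} of $F$ if $CS(f)$ has at least three ideal boundary points.
\end{dfn}

The definition also makes sense for $n=1$. There it says that $F$ has a wall, namely the empty set, if and only if $\geo X\neq\geo F$. In this section we prove:

\begin{thm}
\label{finite}
Every $n$-flat in $X$ has only finitely many walls.
\end{thm}

\subsection{Tripods and mirrors}

Let $\geo f$ be a wall of $F$, and put $C=CS(f)$. By (\ref{dimcs}) and (H1), $\tits C$ is discrete and any two of its points are joined by a line. We have $F=f\times L_{12}$ for a line $L_{12}\subset C$ with endpoints $\eps_1,\eps_2$. A {\bf tripod} $T$ on $F$ consists of such a wall together with a third point $\eps_3\in\geo C$.

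There is a unique normalization of the Busemann functions $b_i$ of the points $\eps_i$ on $C$ for which
\begin{equation}
\label{normal}
\min(b_i+b_j)=0\qquad\hbox{for all } i\neq j .
\end{equation}
The minimum is attained exactly on the lines from $\eps_i$ to $\eps_j$. We define the {\bf mirror} and the {\bf size} of $T$ as
\begin{gather*}
H_T=f\times\{q\in L_{12}:b_1(q)=0\}\subset F,\\
\rho(T)=\min\{b_3(q):q\in C,\ b_1(q)\leq0,\ b_2(q)\leq0\}.
\end{gather*}
The second minimum is taken over a non-empty compact set, and $\rho(T)\geq0$.

\begin{lem}
\label{locfin}
The tripods on $F$ of size $\leq\rho$ whose mirrors meet a given ball belong to finitely many walls.
\end{lem}
\proof
By (\ref{dimcs}), $CS(F)$ is compact; let $D$ be its diameter. Let $T$ be a tripod of size $\leq\rho$ whose mirror contains a point $(a,q_0)\in f\times C$ of the ball $B_R(o)$. Let $q_1\in C$ realize the size. It lies on a line parallel to $L_{12}$, at the same Busemann level as $q_0$, so $d(q_0,q_1)\leq D$. Let $q$ be the point at distance $\rho+1$ from $q_1$ on the ray to $\eps_3$. Then $b_3(q)\leq-1$, hence $b_1(q),b_2(q)\geq1$ by (\ref{normal}). The point $z_T=(a,q)$ lies in $B_{R+D+\rho+1}(o)$.

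The support function $h_{z_T}$ is linear on each side of the linear hyperplane spanned by the wall. If $\nu$ is a unit normal of the mirror and $\xi$ is a point of the wall, then
\[ \kappa(y):=D_\nu h_y(\xi)+D_{-\nu}h_y(\xi) \]
satisfies $\kappa(z_T)=b_1(q)+b_2(q)\geq2$.

Let $T'$ be another such tripod with a different wall, and choose $\xi$ outside that wall. Then $h_{z_{T'}}$ is linear near $\xi$, so $\kappa(z_{T'})=0$. By \ref{derivative}, $\kappa$ is 2-Lipschitz, and hence $d(z_T,z_{T'})\geq1$. The claim follows because balls in $X$ are compact.
\qed

\subsection{Reflecting mirrors}

\begin{lem}
\label{step}
Let $u:F\to G$ be an isometry between $n$-flats, and let $\sigma\subset\geo F$ be a hemisphere such that $b_\zeta\circ u=b_\zeta$ on $F$ for all $\zeta\in\sigma$. Let $T$ be a tripod on $F$ whose wall meets the interior of $\sigma$. Then $u(H_T)$ is the mirror of a tripod on $G$ of the same size as $T$.
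\end{lem}
\proof
We keep the above notation for $T$. Let $\xi\in\geo f$ be an interior point of $\sigma$. By (H5), $G$ is asymptotic to $\xi$. For $x\in F$ the functions $h_{ux}$ and $h_x$ agree near $\xi$. So \ref{derivative} gives
\begin{equation}
\label{match}
B_e\circ p_\xi\circ u=B_e\circ p_\xi\quad\hbox{on $F$, for all }e\in\geo F_\xi .
\end{equation}
In particular $G_\xi$ is parallel to $F_\xi$, and $(uf)_\xi$ is parallel to $f_\xi$.

Write the parallel set of $f_\xi$ in $X_\xi$ as $f_\xi\times Z$. The map $p_\xi$ identifies $C=CS(f)$ and $C'=CS(uf)$ with closed convex subsets of $Z$. If $c\subset G$ is a line asymptotic to $\xi$, then
\[ CS(c)\cap(f_\xi\times Z)=f_\xi\times C' .\]
The flat $G$ corresponds to a line in $C'$ with endpoints $\eps_1,\eps_2$. Let $L_{13}\subset C$ be a line from $\eps_1$ to $\eps_3$. Applying \ref{transport} to $c$ and the $n$-flat $f\times L_{13}$ shows that $\eps_3\in\geo CS(c)$, hence $\eps_3\in\geo C'$. This defines a tripod $T'$ on $G$.

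The Busemann functions $b_i$ of the points $\eps_i$ on $Z$ restrict to Busemann functions on $C$ and on $C'$. They do not increase under the nearest point projections onto $C$ and $C'$. Therefore the normalization (\ref{normal}) is the same for $C$, $Z$ and $C'$, and so is the minimum of $b_3$ on the set $\{b_1\leq0,\ b_2\leq0\}$. Thus $\rho(T')=\rho(T)$.

Finally, on $f_\xi\times Z$ the function $b_1$ agrees up to a constant with $B_e$ for $e=\eps_1$. So (\ref{match}) gives $H_{T'}=u(H_T)$.
\qed

We write $s_H$ for the reflection of $F$ in a hyperplane $H$.

\begin{prop}
\label{reflect}
Let $T,T'$ be tripods on $F$ whose mirrors $H,H'$ are not parallel. Then $s_H(H')$ is the mirror of a tripod on $F$ of the same size as $T'$.
\end{prop}
\proof
We use the above notation for $T$. Choose lines $L_{13},L_{23}\subset C$, where $L_{ij}$ joins $\eps_i$ to $\eps_j$, and put $F_{ij}=f\times L_{ij}$. Let
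\[ F=F_{12}\stackrel{u_1}{\longrightarrow}F_{13}\stackrel{u_3}{\longrightarrow}F_{23}\stackrel{u_2}{\longrightarrow}F_{12}=F \]
be the isometries which are the identity on the factor $f$ and such that $u_i$ preserves $b_i$. Then $u_i$ preserves the Busemann functions of all points in the hemisphere with boundary $\geo f$ and center $\eps_i$.

Start with a point of $F$ at which $b_1=t$. By (\ref{normal}), its successive images satisfy $b_3=-t$, then $b_2=t$, and finally $b_1=-t$. Hence $u_2u_3u_1=s_H$.

The hyperplane $H'$ and its successive images are not parallel to $f$. So their ideal boundaries meet both open hemispheres bounded by $\geo f$ in the respective flat, and we can apply \ref{step} three times.
\qed

\subsection{Proof of \ref{finite}}

Call two hyperplanes {\em oblique} if they are neither parallel nor orthogonal. Let $\cH$ be the set of mirrors in $F$ which are oblique to some mirror. The remaining mirrors have pairwise orthogonal directions, hence at most $n$ directions. So it suffices to treat $\cH$.

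Let $\cH_\rho\subseteq\cH$ consist of the mirrors of tripods of size $\leq\rho$. We claim that $s_H(H')\in\cH_\rho$ whenever $H\in\cH$ and $H'\in\cH_\rho$. By \ref{reflect}, $s_H$ preserves the set of directions of mirrors. So we only need to show that $s_H(H')$ is the mirror of a tripod of size $\leq\rho$. If $H$ and $H'$ are not parallel, this is \ref{reflect} again.

Suppose that they are parallel, and choose a mirror $A$ oblique to $H$. Then $A'=s_H(A)$ is a mirror, and
\[ s_H=s_{A'}\,s_H\,s_A .\]
Now $H'$ is not parallel to $A$. Its image $s_AH'$ is not parallel to $H$, by obliqueness. It is not parallel to $A$ either, so $s_Hs_AH'$ is not parallel to $A'$. Hence \ref{reflect} applies to each of the three reflections in turn, and the claim follows.

By the claim and \ref{locfin}, the hypotheses of \ref{euclid} hold. So $\cH$ has finitely many directions.
\qed

\section{The boundary near regular points}
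\label{secregular}

In sections \ref{secopen} and \ref{secantipodes} we assume, in addition to \ref{standing}:

\begin{ass}
\label{local}
$F$ is an $n$-flat with origin $o$, and $\xi\in\geo F$ has a neighborhood in $\geo F$ consisting of regular points.
\end{ass}

By \ref{regular} the same then holds for $-\xi$. Let $c\subset F$ be the line $c(t)=t\xi$. By \ref{criterion}, $P(c)\cong F\times Z$ with $Z$ compact.

\subsection{Openness in the cone topology}
\label{secopen}

\begin{prop}
\label{open}
All points in a cone topology neighborhood of $\xi$ in $\geo X$ are regular.
\end{prop}
\proof
Choose $\alpha>0$ such that all points of $\geo F$ within distance $\alpha$ of $-\xi$ are regular. By \ref{regular} it suffices to join every point $\eta$ near $\xi$ to one of them by a line.

Let $D$ be the closed $\alpha$-ball around $0$ in $\xi^\perp\subset F$. For $R>0$ and $v\in D$, consider the ray from $R(v-\xi)\in F$ to $\eta$, and let $m_\eta(R,v)$ be its point nearest to $o$. Let $\Phi_\eta(R,v)\in\xi^\perp$ be obtained by projecting this point first to $F$ and then to $\xi^\perp$. Both maps are continuous in $(\eta,R,v)$, and $m_\xi(R,v)=\Phi_\xi(R,v)=Rv$. Put $K=\operatorname{diam}Z+2$.

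\begin{sublem}
\label{apriori}
There are $R_0\geq2/\alpha$ and a neighborhood $O$ of $\xi$ with the following property. If $\eta\in O$, $R\geq R_0$, $\Phi_\eta(R,v)=0$ and $d(m_\eta(R,v),o)\leq K$, then $|v|<\alpha$ and $d(m_\eta(R,v),o)<K$.
\end{sublem}
\proof
Otherwise there are counterexamples with $\eta_k\to\xi$, $R_k\to\infty$ and $v_k\to v$. The rays subconverge to a line $c'$ which joins the point of $\geo F$ in the direction $v-\xi$ to $\xi$. Its endpoints are antipodes, so $v=0$ and $c'\subset P(c)$.

The points $m_{\eta_k}(R_k,v_k)$ converge to the point $(x,z)\in F\times Z$ of $c'$ nearest to $o$. Here $x\perp\xi$, and the vanishing of $\Phi$ gives $x=0$. So this point has distance at most $\operatorname{diam}Z$ from $o$. Both strict inequalities therefore hold for large $k$, a contradiction.
\qed

Shrink $O$ so that $d(m_\eta(R_0,v),R_0v)<1$ for all $\eta\in O$ and $v\in D$. Fix $\eta\in O$ and consider the relatively open subset
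\[ \Omega=\{(R,v):R\geq R_0,\ |v|<\alpha,\ d(m_\eta(R,v),o)<K\} \]
of $[R_0,\infty)\times\xi^\perp$. By \ref{apriori}, $\Phi_\eta$ has no zeros on its relative boundary. So the Brouwer degree at $0$ of $\Phi_\eta(R,\cdot)$ on the slice $\Omega_R$ does not depend on $R$.

The map $\Phi_\eta(R_0,\cdot)$ differs by less than 1 from $v\mapsto R_0v$. Hence it has degree 1 on $D$, and all its zeros lie in $\Omega_{R_0}$. Thus the degree is 1 for all $R\geq R_0$, and in particular $\Omega_R\neq\emptyset$.

We have found rays from points $R(v_R-\xi)$ to $\eta$ which meet $B_K(o)$. As $R\to\infty$ they subconverge to a line joining $\eta$ to a point of $\geo F$ within distance $\alpha$ of $-\xi$.
\qed

\subsection{Antipodes}
\label{secantipodes}

\begin{prop}
\label{antipodes}
Every antipode $\zeta\in\tits X$ of $\xi$ lies together with $\xi$ in a unit $(n-1)$-sphere. In particular, $\xi$ and $\zeta$ are joined by a line.
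\end{prop}

We will obtain the sphere as a limit of boundaries of flats asymptotic to $\xi$. These flats may leave every bounded set, so we first need estimates which are uniform in the flat.

\begin{sublem}
\label{almost}
For every $\eps>0$ there is a cone topology neighborhood $O$ of $\xi$, consisting of regular points, with the following property. If $\eta\in O$ and $G$ is an $n$-flat asymptotic to $\eta$, then there is a linear isometry $A:F\to G$ with
\[ |\beta^G_\eta(p)-\beta^G_\eta(o)-Ap|\leq\eps\qquad\hbox{for all $p\in F$, $|p|\leq1$.} \]
\end{sublem}
\proof
By \ref{open} we only need to consider sequences of regular points $\eta_k\to\xi$ and of $n$-flats $G_k$ asymptotic to $\eta_k$. If $t_k\to\infty$ slowly enough, the rays from $c(-t_k)$ to $\eta_k$ converge to $c$. By admissibility they lie in $n$-flats $G'_k$. Any limit of these flats contains $c$, and so it equals $F$ because $P(c)\cong F\times Z$ with $Z$ compact.

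By \ref{regular}, the 1-Lipschitz map $\beta^{G_k}_{\eta_k}$ is isometric on $G'_k$. After identifying each $G_k$ with $\R^n$, the maps $\beta^{G_k}_{\eta_k}-\beta^{G_k}_{\eta_k}(o)$ therefore subconverge on $F$, locally uniformly, to a linear isometry.
\qed

\begin{sublem}
\label{uniform}
For every $\eps'>0$ there is $r'>0$ with the following property. If $G$ is an $n$-flat asymptotic to $\xi$ and $v,v'\in\geo G$ lie within distance $r'$ of $\xi$, then there is $p\in F$ with $|p|=1$ and
\[ (b_v-b_{v'})(o)-(b_v-b_{v'})(p)\geq(1-\eps')\cdot2\sin\tfrac12\angle(v,v') .\]
\end{sublem}
\proof
Choose $\eps$ with $(2n+1)\eps<\min(\eps',1)$. Then choose $r\in(0,\frac12)$ such that the Tits ball of radius $2r$ around $\xi$ lies in the set $O$ of \ref{almost}. Regard $G$ as a vector space, and let $B\subset G$ be the Euclidean ball of radius $r$ around the unit vector $\xi$. The directions of all vectors in $B$ lie in $O$. So the support functions $h^G_y$ with respect to $G$ are differentiable on $B$, and being convex they are $C^1$ there.

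For $p\in F$ put $g_p=h^G_o-h^G_p$. Then $\nabla g_p(v)=\beta^G_{v/|v|}(p)-\beta^G_{v/|v|}(o)$. By \ref{almost} there are linear isometries $A_v:F\to G$ with
\begin{equation}
\label{gradient}
|\nabla g_p(v)-A_vp|\leq\eps\qquad\hbox{for $v\in B$, $|p|\leq1$.}
\end{equation}
Let $p_1,\dots,p_n$ be an orthonormal basis of $F$, and define $\Psi=\sum g_{p_i}\,p_i:B\to F$. Then $\|D\Psi(v)-A_v^{-1}\|\leq n\eps$. So $D\Psi$ and its inverse have norm at most $\lambda=(1-n\eps)^{-1}$.

Now we argue as in \cite{Jo}. The local inverse of $\Psi$ at $\Psi(\xi)$ can be continued along all radii of the ball of radius $r/\lambda$ around $\Psi(\xi)$, because their lifts have length $<r$. This gives a $\lambda$-Lipschitz right inverse on that ball. The ball $B'\subset B$ of radius $r'=r/\lambda^2$ around $\xi$ is mapped into it, and by connectedness the right inverse is also a left inverse on $B'$. Hence
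\[ |\Psi(v)-\Psi(v')|\geq(1-n\eps)|v-v'|\qquad\hbox{for }v,v'\in B' .\]

Let $v\neq v'$ be unit vectors in $B'$, and let $p$ be the unit vector in the direction of $\Psi(v)-\Psi(v')$. By (\ref{gradient}), the gradient of $g_p-\<p,\Psi\>$ has norm at most $(n+1)\eps$. So $g_p(v)-g_p(v')\geq(1-(2n+1)\eps)|v-v'|$, which is the assertion.
\qed

\noindent{\it Proof of \ref{antipodes}:}
Let $\rho$ be the ray from $o$ to $\zeta$. Choose $n$-flats $G_k\ni\rho(k)$ asymptotic to $\xi$, and let $\zeta_k$ be the antipode of $\xi$ in $\geo G_k$.

We first check that $\zeta_k\to\zeta$ in the cone topology; compare the approximation of antipodes in \cite[section 3]{St1}. By (H5), the left derivative of the convex function $b_\xi\circ\rho$ at $k$ equals $\cos\angle_{\rho(k)}(o,\xi)$ and tends to 1. Hence $\angle_{\rho(k)}(o,\zeta_k)\to\pi$, and the left derivative of $b_{\zeta_k}\circ\rho$ at $k$ tends to $-1$. By convexity, the Busemann function of any accumulation point of $(\zeta_k)$ decreases along $\rho$ with unit speed. So that point is $\zeta$.

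Choose isometries $\gamma_k:S^{n-1}\to\geo G_k$ sending the north pole to $\xi$. Let $\gamma:S^{n-1}\to\geo X$ be their pointwise limit in the cone topology along a non-principal ultrafilter. By semicontinuity, $\gamma$ is 1-Lipschitz for the Tits metric. It sends the poles to $\xi$ and $\zeta$, and therefore it sends meridians to geodesics from $\xi$ to $\zeta$. By (H4) its image lies in a spherical suspension with poles $\xi,\zeta$.

Consider two meridians at angle $\theta$, and let $\theta'\leq\theta$ be the distance between the midpoints of their images. Let $w,w'$ be the points on these meridians at distance $t$ from the north pole. The inequality of \ref{uniform} holds for $\gamma_k(w),\gamma_k(w')$ if $t<r'$. It passes to the limit because the unit sphere of $F$ is compact. Combining it with (\ref{lip}), we get
\[ 2\sin t\,\sin\tfrac{\theta'}{2}=2\sin\tfrac12\angle(\gamma w,\gamma w')\geq(1-\eps')\cdot2\sin t\,\sin\tfrac\theta2 . \]
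Since $\eps'$ was arbitrary, $\theta'=\theta$. So $\gamma$ is an isometric embedding, and its image is the required sphere. By (H1) it bounds a flat, which contains a line from $\zeta$ to $\xi$.
\qed

\subsection{Induction on the rank}

\begin{thm}
\label{structure}
Let $F$ be an $n$-flat in an $n$-admissible space $X$, where $n\geq1$.

1.\ If $n\geq2$, every point of $\geo F$ outside the finitely many walls has a neighborhood in $\tits X$ which is contained in $\geo F$.

2.\ If $\geo X\neq\geo F$, then $F$ has a wall.
\end{thm}
\proof
For $n=1$ part 2 holds by definition. Let $n\geq2$, and assume part 2 for $n-1$. Let $U\subseteq\geo F$ be the complement of the walls. It is invariant under the antipodal map, and by \ref{finite} it is open and dense in $\geo F$.

{\em All points of $U$ are regular.} Suppose that $\xi\in\geo F$ is not regular. Let $c\subset F$ be a line asymptotic to $\xi$, and write $F=\R\times F'$ with $F'\subset Y=CS(c)$. By \ref{criterion}, $\geo Y\neq\geo F'$. By \ref{inherit} and the induction hypothesis, there is a hyperplane $f'\subset F'$ whose cross section in $Y$ has at least three ideal points. This is also the cross section of $\R\times f'$ in $X$. So $\xi$ lies on a wall of $F$.

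Thus every point of $U$ satisfies \ref{local}, and \ref{antipodes} applies to it.

{\em Part 1.} Let $\xi\in U$, and choose $\delta<1$ such that the $3\delta$-ball around $\xi$ in $\geo F$ lies in $U$. Suppose that $\zeta\notin\geo F$ satisfies $\angle(\zeta,\xi)<\delta$. Let $\xi'$ be a point of $\geo F$ nearest to $\zeta$, and put $\delta'=\angle(\zeta,\xi')<\delta$. Then $\xi'\in U$.

The points of $\geo F$ at distance $\pi-\delta'$ from $\xi'$ lie within $3\delta$ of $-\xi$, hence in $U$. By \ref{antipodes}, those among them which are antipodes of $\zeta$ are joined to $\zeta$ by lines. So \ref{nobranch} shows that the direction from $\xi'$ to $\zeta$ is tangent to $\geo F$. By the first variation formula, this contradicts the choice of $\xi'$.

{\em Part 2.} Suppose that $F$ has no wall. By part 1, $\geo F$ is open and closed in $\tits X$. Fix $\xi\in\geo F$. Every point of $\tits X$ is joined to $\xi$ by a Tits geodesic; for antipodes this follows from \ref{antipodes}. So $\tits X$ is connected, and $\geo X=\geo F$.
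\qed

\section{Proofs of the main results}

\subsection{Recognizing the building: Proof of \ref{main} and \ref{addendum}}

We use Stadler's variant of the criterion of Balser and Lytchak. Like that criterion, it rests on \cite{Ly}.

\begin{thm}[{\cite[Theorem 3.2]{St1}}]
\label{recognition}
Let $X$ be a locally compact Hadamard space in which every geodesic lies in an $n$-flat, and suppose that $\dim\tits X=n-1$. If some ball in $\tits X$ is isometric to a ball in the unit $(n-1)$-sphere, then $\tits X$ is a spherical building.
\end{thm}

\noindent{\it Proof of \ref{main} and \ref{addendum}:}
By \ref{admissible}, $X$ is $n$-admissible. Every line lies in an $n$-flat: in \ref{addendum} this is assumed, and in \ref{main} it follows from (H1) and \ref{transport}. By geodesic completeness, the same holds for every segment. Part 1 of \ref{structure} provides the ball required in \ref{recognition}. So $\tits X$ is a spherical building.

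By \cite[sections 3.3 and 3.7]{KL}, $\tits X$ is a join of a unit sphere, possibly empty, and of thick irreducible spherical buildings. Since $X$ is geodesically complete, this join comes from a product decomposition of $X$ \cite[Proposition 2.3.7]{KL}. The factors are again locally compact and geodesically complete.

The factor corresponding to the sphere contains a flat with full ideal boundary, by (H1), and by geodesic completeness it equals this flat. The factors whose boundary has dimension 0 are visibility spaces. The boundaries of the remaining factors are connected, and \ref{leeb} applies to them.
\qed

\subsection{Rigidity of cocompact spaces: Proof of \ref{application}}

By \cite[Theorem C]{Kl}, cocompactness implies that $\dim\tits X=n-1$. In view of \ref{addendum}, it remains to show that no space $X_\xi$ contains an $n$-flat.

Parametrize the rays asymptotic to $\xi$ so that $b_\xi(\rho(t))=-t$. Fix one of them, $\rho_0$, and choose isometries $g_k$ of $X$ such that the sequence $g_k\rho_0(k)$ is bounded. Let $\omega$ be a non-principal ultrafilter. By (\ref{strip}), the assignment
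\[ (s,[\rho])\longmapsto\omega\hbox{-}\!\lim_k\,g_k\,\rho(k-s) \]
is well defined and preserves distances. It extends to an isometric embedding $\R\times X_\xi\hookrightarrow X$. An $n$-flat in $X_\xi$ would therefore give an $(n+1)$-flat in $X$, contrary to the choice of $n$.
\qed

\begin{thebibliography}{CM15}
\addcontentsline{toc}{section}{Bibliography}

\bibitem[Ba85]{Ba}
W.\ Ballmann, {\em Nonpositively curved manifolds of higher rank,} Ann.\ of Math.\ 122 (1985), 597--609.

\bibitem[BL06]{BL}
A.\ Balser and A.\ Lytchak, {\em Building-like spaces,} J.\ Algebra 300 (2006); arXiv:math/0410437.

\bibitem[Bo68]{Bo}
N.\ Bourbaki, {\em Groupes et alg\`ebres de Lie, Chapitres IV--VI,} Hermann 1968.

\bibitem[BH99]{BH}
M.\ Bridson and A.\ Haefliger, {\em Metric spaces of non-positive curvature,} Springer 1999.

\bibitem[BS87]{BS}
K.\ Burns and R.\ Spatzier, {\em Manifolds of nonpositive curvature and their buildings,} Publ.\ Math.\ IHES 65 (1987), 35--59.

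\bibitem[CM15]{CM}
P.-E.\ Caprace and N.\ Monod, {\em An indiscrete Bieberbach theorem: from amenable CAT(0) groups to Tits buildings,} J.\ \'Ec.\ polytech.\ Math.\ 2 (2015), 333--383.

\bibitem[Jo68]{Jo}
F.\ John, {\em On quasi-isometric mappings I,} Comm.\ Pure Appl.\ Math.\ 21 (1968), 77--110.

\bibitem[Kl99]{Kl}
B.\ Kleiner, {\em The local structure of length spaces with curvature bounded above,} Math.\ Z.\ 231 (1999), 409--456.

\bibitem[KL97]{KL}
B.\ Kleiner and B.\ Leeb, {\em Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings,} Publ.\ Math.\ IHES 86 (1997), 115--197.

\bibitem[Le00]{Le}
B.\ Leeb, {\em A characterization of irreducible symmetric spaces and Euclidean buildings of higher rank by their asymptotic geometry,} Bonner Math.\ Schriften 326 (2000); arXiv:0903.0584.

\bibitem[Ly05]{Ly}
A.\ Lytchak, {\em Rigidity of spherical buildings and joins,} Geom.\ Funct.\ Anal.\ 15 (2005), 720--752.

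\bibitem[Ri18]{Ri}
R.\ Ricks, {\em A rank rigidity result for CAT(0) spaces with one-dimensional Tits boundaries,} arXiv:1806.00147.

\bibitem[St22a]{St0}
S.\ Stadler, {\em CAT(0) spaces of higher rank,} arXiv:2202.02302.

\bibitem[St22b]{St1}
S.\ Stadler, {\em CAT(0) spaces of higher rank I,} Geom.\ Funct.\ Anal.\ 34 (2024); numbering as in arXiv:2212.07082.

\bibitem[St22c]{St2}
S.\ Stadler, {\em CAT(0) spaces of higher rank II,} arXiv:2212.07092.

\bibitem[St22d]{St3}
S.\ Stadler, {\em Rank rigidity for CAT(0) spaces without 3-flats,} arXiv:2212.07100.

\bibitem[Ti77]{Ti}
J.\ Tits, {\em Endliche Spiegelungsgruppen, die als Weylgruppen auftreten,} Invent.\ Math.\ 43 (1977), 283--295.

\end{thebibliography}
\end{document}
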